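\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\N{{\mathbb N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title{THE CARTAN--NOCHKA THEOREM FOR DERIVATIVES:\\
THE GOL'DBERG AND MUES CONJECTURES\\ FOR HOLOMORPHIC CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.2cm}

\begin{abstract}
\noindent In 2013, Yamanoi settled the conjectures of Gol'dberg and Mues on
derivatives of meromorphic functions. We extend both results to every dimension.
If the affine coordinates of a transcendental, linearly nondegenerate curve in
$\C P^n$ are derivatives of meromorphic functions, then its Wronskian has
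asymptotically at least as many zeros as the curve has poles. As a consequence,
the hyperplane at infinity enters Nochka's defect relation as if it were
omitted, and the other defects sum to at most $2N-n$.
\end{abstract}

\noindent{\small Mathematics Subject Classification: Primary 32H30; Secondary
30D35, 31A05.}

\noindent{\small Key words and phrases: holomorphic curve, Second Main Theorem,
Wronskian, subgeneral position.}

\section{Introduction and statements}

Consider a holomorphic curve $g:\C\to\C P^n$, and fix a reduced representation
$G=(G_0,\dots,G_n)$ with $\Vert G(0)\Vert=1$, where $\Vert G\Vert=\max_i|G_i|$.
We write
\[
T_g(r):=\int_0^{2\pi}\log\Vert G(re^{i\theta})\Vert\,\frac{d\theta}{2\pi}.
\]
The curve is {\it transcendental} if it is not rational, and in that case
$\log r=o(T_g(r))$. Divisors on $\C$ are regarded as measures. The zero divisor
of a holomorphic function $a$ is $\dv a$, and the reduction of an effective
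divisor $Z$ is $Z^{[1]}$. Put
\[
N(r,Z):=\int\log^+\frac{r}{\max\{1,|z|\}}\,dZ(z).
\]
For a hyperplane $H$ that does not contain the curve, identified with a linear
form, set $N_g(r,H):=N(r,\dv H(G))$ and $N_g^{[1]}(r,H):=N(r,(\dv H(G))^{[1]})$.
The defect of $H$ is
\[
\delta_g(H):=1-\limsup_{r\to\infty}\frac{N_g(r,H)}{T_g(r)}.
\]
If $g$ is linearly nondegenerate, then the Wronskian $W(G)=W(G_0,\dots,G_n)$ is
not identically zero, and $N_W(r):=N(r,\dv W(G))$ counts the points of
hyperosculation of $g$. A family of hyperplanes, with repetitions allowed, is in
{\it $N$-subgeneral position} $(N\geq n)$ if no $N+1$ of its members have a
common point. In this paper the symbol $\Vert$ before an inequality means that
it holds for all $r\geq1$ outside a set $E$ of logarithmic density zero, that
is, $\int_{E\cap[1,r]}dt/t=o(\log r)$.

Cartan \cite{C} proved the case $N=n$ of the following theorem. The general
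case, which he conjectured, is due to Nochka \cite{N}.

\begin{theorem}[Cartan, Nochka]
Let $g$ be linearly nondegenerate, and let $H_1,\dots,H_q$ be hyperplanes in
$N$-subgeneral position. For every $\epsilon>0$,
\[
\Big\Vert\ (q-2N+n-1-\epsilon)T_g(r)\leq\sum_{j=1}^qN_g(r,H_j).
\]
In particular, $\sum_j\delta_g(H_j)\leq2N-n+1$.
\end{theorem}

Much later work has enlarged the class of targets. Ru \cite{R2} treated
hypersurfaces in general position. Dethloff, Tan and Thai \cite{DTT} treated
hypersurfaces in subgeneral position under an extra condition on their
intersections. For work without that condition see Heier--Levin \cite{HL} and
the recent preprint \cite{NC}. On surfaces, Guo, Hou and Xie \cite{GHX} have
obtained the inequality conjectured by Griffiths.

In dimension one there is an improvement of a different kind. The constant $2$
of Nevanlinna is not optimal when $g$ is a {\it derivative}, that is, when all
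its residues vanish. Hayman \cite{Ha} showed that the finite values then have
total defect at most $3/2$, and Mues \cite{M} conjectured the bound $1$.
Gol'dberg conjectured that the distinct poles of $f$ are controlled by the zeros
of $f''$. Frank and Weissenborn \cite{FW} proved this when all poles are simple,
and Yamanoi \cite{Y} proved both conjectures in general.

\begin{theorem}[Yamanoi]\label{ThY}
Let $f$ be a transcendental meromorphic function on $\C$ and let $k\geq1$. In
the usual notation of Nevanlinna theory, for every $\epsilon>0$,
\[
\Big\Vert\ k\,\overline N(r,f)\leq N(r,1/f^{(k+1)})+\epsilon T(r,f).
\]
Moreover, $\sum_{a\in\C}\delta(a,f^{(k)})\leq1$.
\end{theorem}

Our purpose is to prove the corresponding results for holomorphic curves. From
now on $H_0=\{x_0=0\}$ is the hyperplane at infinity, so that $N_g(r,H_0)$
counts the poles of $g$.

\begin{theorem}\label{ThA}
Let $n,k\geq1$ and let $f_1,\dots,f_n$ be meromorphic functions on $\C$. Assume
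that the curve $g=(1:f_1^{(k)}:\cdots:f_n^{(k)})$ is transcendental and linearly
nondegenerate. Then, for every $\epsilon>0$,
\begin{equation}\label{A}
\Big\Vert\ N_g(r,H_0)+n(k-1)N_g^{[1]}(r,H_0)\leq N_W(r)+\epsilon T_g(r).
\end{equation}
\end{theorem}

\begin{theorem}\label{ThB}
Let $g$ be as in Theorem \ref{ThA}. Let $H_1,\dots,H_q$ be hyperplanes such that
$H_0,H_1,\dots,H_q$ are in $N$-subgeneral position, where $q\geq2N-n$. Then, for
every $\epsilon>0$,
\begin{equation}\label{B}
\Big\Vert\ (q-2N+n-\epsilon)T_g(r)+n(k-1)N_g^{[1]}(r,H_0)
\leq\sum_{j=1}^qN_g(r,H_j).
\end{equation}
In particular, $\sum_{j=1}^q\delta_g(H_j)\leq2N-n$.
\end{theorem}

For $k=1$, (\ref{B}) is what Nochka's theorem would give if $g$ omitted $H_0$.
Here, however, nothing is assumed about the number of poles, their
multiplicities, or the growth of $g$. For $n=1$ we have
$N_W(r)=N(r,1/g')+N(r,g)-\overline N(r,g)$, so the two theorems contain Theorem
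\ref{ThY}. Our proof does not use that theorem.

Suppose that $g$ only spans a subspace of dimension $s$. Then $s$ of the
functions $f_i^{(k)}$ are affine coordinates of $g$ in that subspace, and
hyperplanes in general position restrict to hyperplanes in $n$-subgeneral
position. This gives the version of Cartan's conjecture for derivatives.

\begin{corollary}
Let $g=(1:f_1':\cdots:f_n')$ be a transcendental curve spanning a projective
subspace of dimension $s$. If $H_0,H_1,\dots,H_q$ are in general position and
none of them contains the curve, then $\sum_{j=1}^q\delta_g(H_j)\leq2n-s$.
\end{corollary}

These results concern hyperplanes only. We do not know whether Theorem \ref{ThB}
holds for hypersurfaces and algebraically nondegenerate curves, and we do not
address the conjecture of Griffiths. Also, the counting functions on the right
of (\ref{B}) cannot in general be truncated at level $n$. Indeed, the
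Weierstrass function $\wp$ is a derivative and has three totally ramified finite
values.

The proof of Theorem \ref{ThA} has three steps. The first is a local form of
Theorem \ref{ThY} (Proposition \ref{Pscalar}). Here we use Yamanoi's idea of
comparing $f$ with polynomials that depend on the disc under consideration. We
combine it with the potential theoretic method of Eremenko and Sodin \cite{ES},
which reduces any number of such polynomials to two. The second step is the
passage to higher dimension (Theorem \ref{ThW}): in the limit, a lower bound for
the divisors of all linear combinations of $n$ functions gives $n$ times that
bound for the divisor of their Wronskian. The link between the zeros of the
Wronskian and the behaviour of linear combinations is also the subject of
Eremenko's paper \cite{E}, on turning Cartan's inequality into an equality.
These two steps occupy Section 2. The third step, in Sections 3 and 4,
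integrates the local inequality.

We close with examples showing that the statements are sharp. Put $t=e^z$. For
$1\leq j\leq n$ the form $t^{j-1}(1+t)^{-n-1}dt$ has a single pole on the
sphere, so it is exact. Hence there is a rational function $f_j$ of $t$ with
\[
\frac{df_j}{dz}=\frac{t^j}{(1+t)^{n+1}}.
\]
The curve $g$ of Theorem \ref{ThA} then has degree $n+k$ in $t$. Up to a common
constant factor, $G_0=(1+t)^{n+k}$, and $G_j$ is a polynomial of degree $k-1+j$
vanishing to order $j$ at $t=0$. The Wronskian is therefore a polynomial in $t$
with $(n+1)(n+k)-n(n+1)=(n+1)k$ nonzero roots. Thus $N_W(r)$ and the left side
of (\ref{A}) both equal $(n+1)kr/\pi+O(\log r)$, and (\ref{A}) is an asymptotic
equality {\it for all $n$ and $k$}. Each $G_j$ with $j\geq1$ has $k-1$ nonzero
roots, so the same is true of (\ref{B}) for $N=q=n$ and $H_j=\{x_j=0\}$.

For $N>n\geq3$, take $g=(1:z:e^z:ze^z:\cdots:z^{n-2}e^z)$. Choose $N-n+1$
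general hyperplanes containing $\{x_0=x_1=0\}$ and $N-1$ general hyperplanes
containing $\{x_2=\cdots=x_n=0\}$. Together with $H_0$ they are in
$N$-subgeneral position, and all $2N-n$ of them have defect one.

\section{Riesz measures of derivatives and Wronskians}

Let $\D$ be the unit disc. We write $\Delta$ for the Laplacian divided by
$2\pi$, so that $\Delta\log|a|=\dv a$. A function is {\it $\delta$-subharmonic}
if it is a difference of two subharmonic functions. This class is closed under
finite maxima and minima. Equalities and inequalities between such functions are
meant almost everywhere for Lebesgue measure. A {\it measure} is a signed Radon
measure on $\D$.

Throughout this section we fix positive numbers $A_\nu\to\infty$ and a free
ultrafilter on $\N$. All limits in $\nu$ are taken along the ultrafilter, and a
statement about a sequence is only required to hold on a set of indices that
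belongs to it.

Let $\mathcal H$ be the ring of sequences $a=(a_\nu)$ of holomorphic functions
on $\D$ such that, on each compact set $K$, we have $|a_\nu|\leq e^{C_KA_\nu}$
for some constant $C_K$. By the compactness theorem for subharmonic functions
\cite[Section 3.2]{Ho}, there are two possibilities for $A_\nu^{-1}\log|a_\nu|$.
Either it tends to $-\infty$ uniformly on compact sets, and we put
$v(a):=-\infty$. Or it converges in $W^{1,1}_{\rm loc}(\D)$ to a subharmonic
function, which we call $v(a)$.

Let $\mathcal M$ be the ring of quotients $\varphi=a/b$ with $a,b\in\mathcal H$
and $v(b)\ne-\infty$, and put $v(\varphi):=v(a)-v(b)$. We call $\varphi$
{\it negligible} if $v(\varphi)=-\infty$. The ring $\mathcal M$ is closed under
differentiation and under division by non-negligible elements. We have
\begin{equation}\label{val}
v(\varphi\psi)=v(\varphi)+v(\psi),\quad
v(\varphi+\psi)\leq\max\{v(\varphi),v(\psi)\},\quad
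v(\varphi')\leq v(\varphi).
\end{equation}
For negligible $\varphi$ the last inequality follows from Cauchy's estimates.
Otherwise it holds because
$A_\nu^{-1}|\varphi_\nu'/\varphi_\nu|=|\nabla(A_\nu^{-1}\log|\varphi_\nu|)|$ is
bounded in $L^1_{\rm loc}$. It follows from (\ref{val}) that
\begin{equation}\label{valW}
v(W(\varphi_1,\dots,\varphi_n))\leq v(\varphi_1)+\cdots+v(\varphi_n).
\end{equation}

Let $\mathcal K\subset\mathcal H$ consist of the sequences of constants. For a
polynomial $P\in\mathcal K[z]$, the function $v(P)$ is a constant, possibly
$-\infty$, namely the largest value of $v$ on the coefficients of $P$. Finally,
suppose that $Z=(Z_\nu)$ is a sequence of divisors with
$0\leq Z_\nu\leq\dv b_\nu$ for some non-negligible $b\in\mathcal H$. Then we
write $[Z]$ for the weak limit of $Z_\nu/A_\nu$. In particular,
$[\dv b]=\Delta v(b)$.

\begin{lemma}\label{Lprim}
Let $\varphi=a/b\in\mathcal M$, and assume that each $\varphi_\nu$ has a
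meromorphic primitive $\Phi_\nu$ on $\D$. Then the primitives can be chosen so
that $b\Phi\in\mathcal H$.
\end{lemma}

\begin{proof}
The functions $b_\nu\Phi_\nu$ are holomorphic, and
$u_\nu=A_\nu^{-1}\log|b_\nu|$ is bounded in $W^{1,1}_{\rm loc}$. By Fubini's
theorem there are $t_\nu\in(1/4,1/2)$ such that $u_\nu$ is uniformly bounded on
$|z|=t_\nu$. Normalize by $\Phi_\nu(t_\nu)=0$. Let $1/2<s<1$. In the same way we
find a circle of radius in $(s,(1+s)/2)$, and a radial segment joining it to the
first circle, on which $|u_\nu|\leq C_s$. On these three curves
$|\varphi_\nu|\leq e^{C'_sA_\nu}$. Integrating along them and applying the
maximum principle to $b_\nu\Phi_\nu$ gives the required bound on $|z|\leq s$.
\end{proof}

\begin{lemma}\label{Linf}
Let $\varphi\in\mathcal M$ and $j\geq1$, with $\varphi^{(j)}$ not negligible.
Then there are polynomials $P_1,P_2,\ldots\in\mathcal K[z]$ of degree less than
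$j$ such that
\[
v(\varphi^{(j)})=\inf_iv(\varphi-P_i).
\]
\end{lemma}

\begin{proof}
First let $j=1$. Put $u_\nu=A_\nu^{-1}\log|\varphi'_\nu|$ and $u=v(\varphi')$.
Choose a representative of $u$ which is continuous on almost all horizontal and
vertical segments. Let $m$ be the essential infimum of the family
$v(\varphi-c)$, $c\in\mathcal K$. It is the infimum of a countable subfamily,
and $m\geq u$ by (\ref{val}).

Suppose that $m\neq u$. Then there are a real number $t$, a number $\eta>0$ and
a set $E$ of positive area on which $u<t$ and $m>t+\eta$. We may assume that $E$
lies in a closed square in $\D$ with sides parallel to the axes. Almost every
point $(x,y)\in E$ has two closed intervals $J\ni x$ and $I\ni y$ with rational
endpoints such that $J\times I$ lies in the square and $u<t$ on $J\times\{y\}$
and on $\{x\}\times I$. After shrinking $E$, we may assume that the same $I$ and
$J$ serve for all its points. We obtain sets $X\subset J$ and $Y\subset I$ of
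positive length, with $E\subset X\times Y$, such that $u<t$ on $X\times I$ and
on $J\times Y$.

Convergence in $W^{1,1}(J\times I)$ gives
\[
\int_J\sup_{y\in I}|u_\nu-u|\,dx\to0,\qquad
\int_I\sup_{x\in J}|u_\nu-u|\,dy\to0.
\]
So there are $x_\nu\in X$ and $Y_\nu\subset Y$, with the length of
$Y\setminus Y_\nu$ tending to $0$, such that
$|\varphi_\nu'|\leq e^{(t+\eta)A_\nu}$ on $\{x_\nu\}\times I$ and on
$J\times Y_\nu$. Let $c_\nu$ be a value of $\varphi_\nu$ on
$\{x_\nu\}\times I$. Integrating along two segments, we get
\[
|\varphi_\nu-c_\nu|\leq4e^{(t+\eta)A_\nu}\quad\text{on }J\times Y_\nu.
\]
Since $A_\nu^{-1}\log|\varphi_\nu|$ is bounded in $L^1(J\times I)$, this implies
that $c=(c_\nu)$ belongs to $\mathcal K$. It also implies that
$v(\varphi-c)\leq t+\eta$ on $J\times Y$, contrary to the choice of $E$.

For $j>1$, write $v(\varphi^{(j)})=\inf_iv(\varphi^{(j-1)}-c_i)$ and apply the
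induction hypothesis to each $\varphi-c_iz^{j-1}/(j-1)!$.
\end{proof}

We need the following case of a theorem of Eremenko and Sodin \cite{ES}.

\begin{theorem}[Eremenko--Sodin]\label{ThES}
Let $u,u_1,u_2,u_3$ be subharmonic in a disc, with $u=\max\{u_i,u_j\}$ whenever
$i\neq j$. Then $\Delta u_1+\Delta u_2+\Delta u_3\geq\Delta u$.
\end{theorem}

Call two nonnegative functions {\it disjoint} if their minimum is zero.

\begin{lemma}\label{Lthree}
Let $h_1,h_2,h_3$ be pairwise disjoint nonnegative $\delta$-subharmonic
functions. Write $\Delta h_i=\eta_i\rho$ with a positive measure $\rho$. Then,
at $\rho$-almost every point, at most two of the densities $\eta_i$ are
positive.
\end{lemma}

\begin{proof}
Let $r_1,r_2,r_3$ be positive rationals. On a relatively compact disc, take a
subharmonic function $u$ with $\Delta u=(\max_ir_i\eta_i^+)\rho$. The functions
$u_i=u-r_ih_i$ have subharmonic representatives, and these satisfy the
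hypothesis of Theorem \ref{ThES}. Hence
$\sum_ir_i\eta_i\leq2\max_ir_i\eta_i^+$ holds $\rho$-almost everywhere,
simultaneously for all choices of the $r_i$. At a point where all $\eta_i$ are
positive, this fails when each $r_i$ is close to $1/\eta_i$.
\end{proof}

\begin{lemma}\label{Ltree}
Let $\varphi\in\mathcal M$, and let $\mathcal S\subset\mathcal K[z]$ be a
nonempty finite set such that $x_P:=v(\varphi-P)\ne-\infty$ for all
$P\in\mathcal S$. Let $\lambda$ be a measure with $\Delta x_P\geq\lambda$ for
all $P\in\mathcal S$. Assume that one of the following conditions holds:

$(i)$ $\Delta\min\{x_P,x_Q\}\geq\lambda$ for all $P,Q\in\mathcal S$ with $P-Q$
not negligible;

$(ii)$ $\Delta x_P+\Delta x_Q\geq\lambda$ for all such $P,Q$.

\noindent Then $m:=\min_{P\in\mathcal S}x_P$ satisfies $\Delta m\geq\lambda$.
\end{lemma}

\begin{proof}
Put $t_{PQ}=v(P-Q)$. These are constants satisfying the ultrametric inequality,
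and by (\ref{val}),
\begin{equation}\label{ultra}
x_Q\leq\max\{x_P,t_{PQ}\},\qquad t_{PQ}\leq\max\{x_P,x_Q\}.
\end{equation}
If $t_{PQ}=-\infty$ then $x_P=x_Q$. So we may assume that $t_{PQ}$ is finite for
$P\ne Q$, and that $\#\mathcal S\geq2$.

By a {\it cluster} we mean a proper subset of $\mathcal S$ of the form
$\{Q:t_{PQ}\leq s\}$, where $P\in\mathcal S$ and $s\geq-\infty$. Two clusters
are nested or disjoint. For a cluster $C$, and also for $C=\mathcal S$, let
$s_C=\max_{P,Q\in C}t_{PQ}$. For a cluster $C$, let
$t_C=\min\{t_{PQ}:P\in C,\ Q\notin C\}$. Then $t_C=s_{C^+}$, where $C^+$ is the
next larger cluster, or $\mathcal S$ if there is none. Define
\[
h_C:=\max\{x_P,t_C\}-\max\{x_P,s_C\}\quad(P\in C),\qquad
x^*:=\max\{x_P,s_{\mathcal S}\}\quad(P\in\mathcal S).
\]
By (\ref{ultra}) these functions do not depend on $P$. We have $h_C\geq0$, and
by telescoping, $x_P=x^*-\sum_{C\ni P}h_C$.

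Where $h_C>0$ we have $x_P<t_C$ for all $P\in C$. So the second inequality in
(\ref{ultra}) shows that disjoint clusters give disjoint functions. At almost
every point, the clusters with $h_C>0$ therefore form a chain. It follows that,
for every nonempty $\mathcal T\subset\mathcal S$,
\begin{equation}\label{layers}
\min_{P\in\mathcal T}x_P=x^*-\sum_{C\cap\mathcal T\ne\varnothing}h_C.
\end{equation}

Choose a positive measure $\rho$ with respect to which $\lambda$, $\Delta x^*$
and all $\Delta h_C$ are absolutely continuous. We compare densities at a
$\rho$-typical point, and denote each density by the same symbol as its measure.
Call a cluster $C$ {\it positive} if $\Delta h_C>0$ at this point. The minimal
positive clusters are pairwise disjoint, so by Lemma \ref{Lthree} there are at
most two of them.

{\bf Case 1:} there is at most one. Choose $P$ lying in all positive clusters.
By (\ref{layers}),
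\[
\Delta m=\Delta x_P-\sum_{C\not\ni P}\Delta h_C\geq\Delta x_P\geq\lambda.
\]

{\bf Case 2:} there are two, say $C_1\ni P$ and $C_2\ni Q$. Every positive
cluster meets $\{P,Q\}$, so (\ref{layers}) gives
$\Delta m\geq\Delta\min\{x_P,x_Q\}$. By (\ref{ultra}), the function
$y=\max\{x_P,x_Q\}-t_{PQ}$ is nonnegative and disjoint from $h_{C_1}$ and
$h_{C_2}$. Lemma \ref{Lthree} gives $\Delta y\leq0$ at our point. Therefore
\[
\Delta m\geq\Delta\min\{x_P,x_Q\}=\Delta x_P+\Delta x_Q-\Delta y
\geq\Delta x_P+\Delta x_Q.
\]
Either $(i)$ or $(ii)$ now gives $\Delta m\geq\lambda$.
\end{proof}

\begin{proposition}\label{Pscalar}
Let $F\in\mathcal M$ and $j\geq1$, with $F^{(j)}$ not negligible. Let $\Pi_\nu$
be the pole divisor of $F'_\nu$. Then $\Delta v(F^{(j)})\geq-[\Pi]$.
\end{proposition}

\begin{proof}
For $P\in\mathcal K[z]$ of degree less than $j$, put $x_P=v(F-P)$. Then
$x_P\geq v(F^{(j)})$ and $\Delta x_P\geq-[\Pi]$. By Lemma \ref{Linf},
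$v(F^{(j)})$ is a decreasing limit, hence a limit in $L^1_{\rm loc}$, of finite
minima of such functions. So it is enough to check condition $(i)$ of Lemma
\ref{Ltree} with $\lambda=-[\Pi]$.

Assume that $t=v(Q-P)$ is finite, and put $\varphi=(F-P)/(Q-P)$. Then
$v(\varphi)=x_P-t$ and $v(\varphi-1)=x_Q-t$. The maximum of these two functions
is $v(\varphi)^+$. Hence
\[
\min\{x_P,x_Q\}=t+v(\varphi)+v(\varphi-1)-v(\varphi)^+.
\]
Let $\zeta_0,\zeta_1,\zeta_\infty$ and $\overline\zeta_\infty$ be the limits,
after division by $A_\nu$, of the divisors of zeros, of $1$-points, of poles and
of distinct poles of $\varphi_\nu$. Let $\sigma_\nu$ be the pullback by
$\varphi_\nu$ of the spherical area form of total mass one. It is the sum of
$\Delta\log(1+|\varphi_\nu|^2)^{1/2}$ and the pole divisor. So
$\sigma_\nu/A_\nu$ tends to $\sigma:=\Delta v(\varphi)^++\zeta_\infty$, and
\begin{equation}\label{two}
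\Delta\min\{x_P,x_Q\}=\zeta_0+\zeta_1-\sigma-\zeta_\infty.
\end{equation}

Let $B_s\subset\D$ be the closed disc of radius $s$ about a given point.
Ahlfors' second fundamental theorem \cite[Chapter 5]{Ha} states that
\[
\sigma_\nu(B_s)\leq\#\big(B_s\cap\varphi_\nu^{-1}\{0,1,\infty\}\big)+hL_\nu(s),
\]
where $h$ is an absolute constant and $L_\nu(s)$ is the spherical length of
$\varphi_\nu|_{\partial B_s}$. By the Cauchy--Schwarz inequality,
$\int_{s_1}^{s_2}L_\nu(s)\,ds=O(A_\nu^{1/2})$. Average over $[s_1,s_2]$, divide
by $A_\nu$ and pass to the limit. Then let $s_1$ and $s_2$ decrease to $s$. We
obtain $\sigma(B_s)\leq(\zeta_0+\zeta_1+\overline\zeta_\infty)(B_s)$ for every
closed disc $B_s\subset\D$. By differentiation of measures,
$\sigma\leq\zeta_0+\zeta_1+\overline\zeta_\infty$.

So the right side of (\ref{two}) is at least
$-\zeta_\infty-\overline\zeta_\infty$. Since $Q_\nu-P_\nu$ has fewer than $j$
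zeros, we have $\zeta_\infty+\overline\zeta_\infty=[\Pi]$. This proves $(i)$.
\end{proof}

By a {\it unit combination} of $h_1,\dots,h_n\in\mathcal M$ we mean an element
$\sum_ic_ih_i$ with $c_i\in\mathcal K$ and $\sum_i|c_{i\nu}|^2=1$ for all $\nu$.
A unitary change of the $h_i$ does not alter the modulus of their Wronskian.
Hence, by (\ref{valW}), if the Wronskian is not negligible then no unit
combination is negligible.

\begin{theorem}\label{ThW}
Let $h_1,\dots,h_n\in\mathcal M$, and assume that $W=W(h_1,\dots,h_n)$ is not
negligible. Let $\lambda$ be a measure such that $\Delta v(e)\geq\lambda$ for
every unit combination $e$. Then $\Delta v(W)\geq n\lambda$.
\end{theorem}

\begin{proof}
The case $n=1$ is trivial. Let $n=2$. Put $\varphi=h_2/h_1$ and
$\mu=\lambda-\Delta v(h_1)$, so that $\mu\leq0$. For $c\in\mathcal K$, the
element $h_2-ch_1$ is $(1+|c|^2)^{1/2}$ times a unit combination. Therefore
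\[
\Delta v(\varphi-c)\geq\mu\geq2\mu.
\]
So Lemma \ref{Ltree}\,$(ii)$ applies to every finite subset of $\mathcal K$,
with $2\mu$ as the lower bound. By Lemma \ref{Linf},
$\Delta v(\varphi')\geq2\mu$. Since $W=h_1^2\varphi'$, we get
$\Delta v(W)\geq2\lambda$.

Now let $n\geq3$, and assume the theorem for $n-1$ functions. A family of
measures that is bounded below has a greatest lower bound. Let
$\lambda_0\geq\lambda$ be the greatest lower bound of the measures
$\Delta v(e)$, where $e$ runs over all unit combinations.

Take any unit combination $e_1$, and complete it to a unitary transform
$e_1,\dots,e_n$ of $h_1,\dots,h_n$. Put
$\widehat e_i=e_1(e_i/e_1)'=W(e_1,e_i)/e_1$ for $i\geq2$. Then
\begin{equation}\label{reduce}
W(e_1,\dots,e_n)=e_1\,W(\widehat e_2,\dots,\widehat e_n),
\end{equation}
so the Wronskian on the right is not negligible. A unit combination of the
$\widehat e_i$ is thus not negligible, and it has the form $W(e_1,e)/e_1$ with
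$e$ a unit combination of $e_2,\dots,e_n$. Unit combinations of $e_1$ and $e$
are unit combinations of the $h_i$. Hence the case of two functions gives
\[
\Delta v\big(W(e_1,e)/e_1\big)\geq2\lambda_0-\Delta v(e_1).
\]
By (\ref{reduce}) and the induction hypothesis,
\[
\Delta v(W)\geq\Delta v(e_1)+(n-1)\big(2\lambda_0-\Delta v(e_1)\big),
\]
that is,
\[
(n-2)\,\Delta v(e_1)\geq2(n-1)\lambda_0-\Delta v(W).
\]
The right side does not depend on $e_1$. So we may replace $\Delta v(e_1)$ by
the greatest lower bound $\lambda_0$. This gives
$\Delta v(W)\geq n\lambda_0\geq n\lambda$.
\end{proof}

\section{Some lemmas}

Fix $n$ and $k$. Call a holomorphic map $G$ from a disc, or from $\C$, to
$\C^{n+1}\setminus\{0\}$ {\it admissible} if $W(G)\not\equiv0$ and there are
meromorphic functions $f_i$ with $g_i:=G_i/G_0=f_i^{(k)}$ for $1\leq i\leq n$.
For such $G$ put
\[
\Pi(G):=\dv G_0-(k-1)(\dv G_0)^{[1]},\qquad
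Z(G):=\dv G_0+n(k-1)(\dv G_0)^{[1]}.
\]
If the largest pole order of the $f_i$ at a point is $\mu\geq1$, then $G_0$
vanishes there to order $\mu+k$. Hence $\Pi(G)$ is the pole divisor of the
vector $(f_1',\dots,f_n')$. We also have
\begin{equation}\label{ident}
Z(G)=(n+1)\dv G_0-n\,\Pi(G),\qquad W(G)=G_0^{n+1}\,W(g_1',\dots,g_n').
\end{equation}

\begin{lemma}\label{Llocal}
For every $\eta>0$ there is a constant $C(\eta)$ with the following property.
Let $G$ be admissible on $\D$, with $\Vert G\Vert\leq1$ and $W(G)(0)\ne0$. Let
$\chi\geq0$ be a $1$-Lipschitz function vanishing for $|z|\geq1/2$. Then
\[
\int\chi\,d\big(Z(G)-\dv W(G)\big)\leq-\eta\log|W(G)(0)|+C(\eta).
\]
\end{lemma}

\begin{proof}
Otherwise there are $G_\nu$ and $\chi_\nu$ for which the left side exceeds
$\eta A_\nu$, where $A_\nu:=\nu-\log|W(G_\nu)(0)|$. By Cauchy's estimates,
$A_\nu\to\infty$. We apply Section 2 with these $A_\nu$, and write $G$ for the
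sequence $(G_\nu)$.

Since $|W(G_\nu)(0)|\geq e^{-A_\nu}$, the element $W(G)$ is not negligible. By
(\ref{valW}), neither is $G_0$. Thus $g_i\in\mathcal M$, and $k$ applications of
Lemma \ref{Lprim} allow us to take $f_i\in\mathcal M$. Every unit combination of
$g_1',\dots,g_n'$ has the form $F^{(k+1)}$ with $F=\sum_ic_if_i$, and the pole
divisor of $F'$ is at most $\Pi(G)$. By Proposition \ref{Pscalar} and Theorem
\ref{ThW},
\[
\Delta v\big(W(g_1',\dots,g_n')\big)\geq-n[\Pi(G)].
\]
By (\ref{ident}) this says that $[\dv W(G)]\geq[Z(G)]$. On the other hand, the
$\chi_\nu$ converge uniformly to some $\chi\geq0$, and our assumption gives
$\int\chi\,d([Z(G)]-[\dv W(G)])\geq\eta$. This is a contradiction.
\end{proof}

In the rest of the paper, $g$ is the curve of Theorem \ref{ThA} and $G$ is its
reduced representation. We abbreviate $T=T_g$, $W=W(G)$, $Z=Z(G)$ and
$\Pi=\Pi(G)$, and we put
\[
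M(r):=N_W(r)-N(r,Z).
\]

\begin{lemma}\label{Lsmooth}
Let $r\geq2$, $0\leq r'<r$ and $R>0$. Let $\kappa\geq0$ be a Lipschitz function
supported in $\{r'\leq|z|\leq r\}$, and let $|\Omega|$ be the area of
$\Omega=\{r'-R\leq|z|\leq r+R\}$. Then, for every $\eta>0$,
\[
\int\kappa\,d(Z-\dv W)\leq C\,(\sup\kappa+R\Lip\kappa)\,\frac{|\Omega|}{R^2}
\Big(\eta\,T(r+2R)+\eta\log^+\frac1R+C'\Big).
\]
Here $C$ depends only on $n$, and $C'$ depends only on $\eta$, $k$ and $G$.
\end{lemma}

\begin{proof}
Fix a Lipschitz function $\beta\geq0$ of integral one, supported in
$|w|\leq1/2$. With $dS$ denoting Lebesgue measure, we have
\begin{equation}\label{partition}
\kappa(z)=R^{-2}\int_\Omega\kappa(z)\,\beta\Big(\frac{z-a}R\Big)\,dS(a).
\end{equation}
The functions $\chi_a(w)=\kappa(a+Rw)\beta(w)$ have Lipschitz constant at most
$\Lambda:=C_\beta(\sup\kappa+R\Lip\kappa)$.

Let $a\in\Omega$ with $W(a)\neq0$. Let $\psi_a$ be holomorphic on $|z-a|<R$,
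with real part equal to the Poisson integral of $\log\Vert G\Vert$. The map
$w\mapsto(e^{-\psi_a}G)(a+Rw)$ is admissible on $\D$ and has norm at most $1$.
Applying Lemma \ref{Llocal} to it and to $\chi_a/\Lambda$, we get
\begin{multline*}
\int\kappa(z)\,\beta\Big(\frac{z-a}R\Big)\,d(Z-\dv W)(z)\\
\leq\Lambda\eta\Big((n+1)\operatorname{Re}\psi_a(a)-\log|W(a)|
-\frac{n(n+1)}2\log R\Big)+\Lambda C(\eta).
\end{multline*}

We average over $a\in\Omega$. The mean of $\operatorname{Re}\psi_a(a)$ is the
integral of $\log\Vert G\Vert$ against a rotation invariant probability measure
on $|z|\leq r+2R$. So it is at most $T(r+2R)$. The mean of $\log|W|$ is bounded
below by a constant depending only on $G$. Indeed, its circular means increase
with the radius, it is integrable on $\D$, and $\Omega$ contains
$\{1\leq|z|\leq2\}$ whenever it meets $\D$. The lemma now follows from
(\ref{partition}).
\end{proof}

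The next lemma is needed for curves of slow growth.

\begin{lemma}\label{Lslow}
Let $\rho_\nu\to\infty$ and $r_\nu/\rho_\nu\to\infty$. Then
$\liminf_{\nu\to\infty}M(\rho_\nu)/T(r_\nu)\geq0$.
\end{lemma}

\begin{proof}
Put $A_\nu=T(r_\nu)$. It is enough to show that $\lim M(\rho_\nu)/A_\nu\geq0$
along every free ultrafilter. Since $g$ is transcendental, fixed powers of
$r_\nu$ and $\rho_\nu$ are $e^{o(A_\nu)}$. So the factors caused by the changes
of variable below do not affect $v$.

Let $\psi_\nu$ be holomorphic on $|z|<r_\nu$, with real part equal to the
Poisson integral of $\log\Vert G\Vert$. Then $\Vert e^{-\psi_\nu}G\Vert\leq1$.
Put $b_\nu=e^{-\psi_\nu}G_0$. For $1\leq t<r_\nu$, the mean of $\log|b_\nu|$ on
$|z|=t$ is at least $-A_\nu-O(1)$. Thus $b$ is not negligible, either in the
variable $z/r_\nu$ or in the variable $w=z/(2\rho_\nu)$. Apply Lemma \ref{Lprim}
$k$ times in the variable $z/r_\nu$. It gives polynomials $p_{i\nu}$ of degree
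less than $k$ such that $|b_\nu(f_i+p_{i\nu})|\leq e^{CA_\nu}$ on
$|z|\leq r_\nu/2$.

From now on we work in the variable $w$. Let $\mathcal M_0\subset\mathcal M$
consist of the quotients whose numerator and denominator are holomorphic and
bounded by $e^{O(A_\nu)}$ on discs about $0$ with radii tending to infinity.
This subring contains $\mathcal K[w]$ and the sequences
$\widetilde f_i=(f_i+p_{i\nu})$. It is closed under differentiation and under
division by non-negligible elements. A subharmonic function on $\C$ which is
bounded above is constant. Hence $v(\varphi)$ is a constant for every
$\varphi\in\mathcal M_0$. This constant is the limit of the means of
$A_\nu^{-1}\log|\varphi_\nu|$ on the circle $|w|=1/2$, that is, on
$|z|=\rho_\nu$.

Let $h_i=\widetilde f_i^{\,(k+1)}$ and $\omega=v(W(h_1,\dots,h_n))$. By
(\ref{ident}) and Jensen's formula,
\begin{equation}\label{omega}
\omega=\lim A_\nu^{-1}\big(N_W(\rho_\nu)-(n+1)N(\rho_\nu,\dv G_0)\big).
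\end{equation}
In particular, $\omega$ is finite.

Let $\eta>0$. We claim that there are elements
$e_i=h_i+\sum_{l<i}c_{il}h_l$, with $c_{il}\in\mathcal K$, such that
$\sum_iv(e_i)\leq\omega+\eta$. This holds for any $n$ elements of $\mathcal M_0$
with non-negligible Wronskian, by induction on $n$. Indeed, take $e_1=h_1$. By
(\ref{reduce}) and the induction hypothesis, after a triangular change of
$h_2,\dots,h_n$ we have
\[
v(h_1)+\sum_{i\geq2}v\big(h_1(h_i/h_1)'\big)\leq\omega+\eta/2.
\]
By Lemma \ref{Linf}, the constant $v(h_1(h_i/h_1)')$ is the infimum of the
constants $v(h_i-ch_1)$, $c\in\mathcal K$. This proves the claim.

Put $F_i=\widetilde f_i+\sum_{l<i}c_{il}\widetilde f_l$, so that
$e_i=F_i^{(k+1)}$. By Lemma \ref{Linf} again, there are $P_i\in\mathcal K[w]$ of
degree at most $k$ with
\begin{equation}\label{slowupper}
\sum_{i=1}^nv(F_i-P_i)\leq\omega+2\eta.
\end{equation}

Let $B$ be an entire function with divisor $\Pi$. The functions
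$Bf_1,\dots,Bf_n,B,Bz,\dots,Bz^k$ are entire. They are linearly independent
because $g$ is linearly nondegenerate. Each function $B\cdot(F_i-P_i)_\nu$ is a
linear combination of them in which one coefficient equals $1$. By compactness
of the unit sphere of coefficients, the mean of the logarithm of its modulus on
$|z|=1$ is bounded below independently of $\nu$. By subharmonicity the same
bound holds on $|z|=\rho_\nu$. Therefore
\[
v(F_i-P_i)\geq-\lim A_\nu^{-1}N(\rho_\nu,\Pi).
\]
Insert this in (\ref{slowupper}) and let $\eta\to0$. By (\ref{omega}) and
(\ref{ident}), we get $\lim M(\rho_\nu)/A_\nu\geq0$.
\end{proof}

\begin{lemma}\label{Lgrowth}
Let $0<\epsilon<1$. For large $r$ define $d(r)>0$ by
$T(re^{-d(r)})=\epsilon T(r)$, and put $d^*(r)=\min\{d(r),1\}$. Let $m$ be an
integer with $2^{-m}\leq\epsilon$, and let $0<c<1$. Then
\begin{equation}\label{good}
T(re^{cd^*(r)})\leq2T(r)\qquad\text{and}\qquad d(r)\geq\frac{1-\epsilon}{T(r)}
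\end{equation}
outside a set of upper logarithmic density at most $c(m+1)$.
\end{lemma}

\begin{proof}
The function $\tau(s)=T(e^s)$ is convex, increasing and unbounded. Define $s_j$
by $\tau(s_j)=2^j$. Suppose that the first inequality fails at $r=e^s$, with
$s_j\leq s<s_{j+1}$. Then $s_{j+1}-s<c\,d^*(r)$. Also $s-d(r)\geq s_{j-m}$. So
these $s$ form a set of length at most $c\min\{1,s_{j+1}-s_{j-m}\}$. Summing
over $j$, we see that their total length in $[0,S]$ is at most $c(m+1)S+O(1)$.

By convexity, $(1-\epsilon)\tau(s)\leq d(r)\tau'(s)$. Since
$\int^\infty\tau'\tau^{-2}\,ds<\infty$, we have $\tau'\leq\tau^2$ outside a set
of finite length. This gives the second inequality.
\end{proof}

Finally, we recall two known results. For a hyperplane $H$ put
$\ell_H=\log(\Vert G\Vert/|H(G)|)$. For hyperplanes $H_0,\dots,H_q$ put
$\Lambda_g=\max_K\sum_{j\in K}\ell_{H_j}$, where $K$ runs over the sets of $n+1$
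indices whose linear forms are independent.

\begin{lemma}[Nochka \cite{N}; see also {\cite[Section 2]{DTT}}]\label{LNochka}
Let $H_0,\dots,H_q$ be in $N$-subgeneral position, with $q\geq2N-n$. There are
constants $0<\omega_j\leq\Theta\leq1$ such that
\[
\sum_{j=0}^q\omega_j=\Theta(q-2N+n)+n+1\qquad\text{and}\qquad
\sum_{j=0}^q\omega_j\ell_{H_j}\leq\Lambda_g+O(1).
\]
\end{lemma}

\begin{lemma}[Cartan's theorem in the form of {\cite[Theorem 2.3]{R1}}]
\label{LCartan}
For every $\epsilon>0$, outside a set of radii of finite Lebesgue measure,
\[
\int_0^{2\pi}\Lambda_g(re^{i\theta})\,\frac{d\theta}{2\pi}+N_W(r)
\leq(n+1+\epsilon)T(r).
\]
\end{lemma}

\section{Proof of Theorems \ref{ThA} and \ref{ThB}}

We begin with Theorem \ref{ThA}. Fix $0<\epsilon<1$ and $0<c<1$. We shall show
that
\begin{equation}\label{goal}
\liminf_{\nu\to\infty}\frac{M(r_\nu)}{T(r_\nu)}\geq-2nk\epsilon
\end{equation}
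for every sequence $r_\nu\to\infty$ satisfying (\ref{good}). After passing to a
subsequence, we may assume that $d_\nu=d(r_\nu)$ is bounded or tends to
infinity. Put $R_\nu=c\,d^*(r_\nu)\,r_\nu/2$. By (\ref{good}),
\begin{equation}\label{sizes}
T(r_\nu+2R_\nu)\leq2T(r_\nu),\qquad\log^+(1/R_\nu)=O(\log T(r_\nu)).
\end{equation}

{\bf Case 1:} $d_\nu$ is bounded. Put
\[
x(z)=\log^+\frac{r_\nu}{\max\{1,|z|\}},\qquad
\kappa=\big(d_\nu-|x-d_\nu|\big)^+.
\]
For large $\nu$, the function $\kappa$ is supported in
$\{r_\nu e^{-2d_\nu}\leq|z|\leq r_\nu\}$. We apply Lemma \ref{Lsmooth} with
$R=R_\nu$. Here
\[
\sup\kappa+R_\nu\Lip\kappa=O(d_\nu),\qquad|\Omega|/R_\nu^2=O(1/d_\nu).
\]
Since $\eta$ is arbitrary, (\ref{sizes}) gives
$\int\kappa\,d(Z-\dv W)\leq o(T(r_\nu))$.

Next, $0\leq x-\kappa\leq2(x-d_\nu)^+$ and $Z\leq nk\dv G_0$. By Jensen's
formula and the definition of $d_\nu$,
\[
\int(x-\kappa)\,d(Z-\dv W)\leq2N(r_\nu e^{-d_\nu},Z)
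\leq2nk\epsilon\,T(r_\nu)+O(1).
\]
The sum of the two integrals is $-M(r_\nu)$. This proves (\ref{goal}) in Case 1.

{\bf Case 2:} $d_\nu\to\infty$. Then $R_\nu=cr_\nu/2$ for large $\nu$. Fix
$K>1$, and apply Lemma \ref{Lsmooth} with $r'=0$ to
\[
\kappa(z)=\min\{\log K,\ \log^+(r_\nu/|z|)\}.
\]
Both $\sup\kappa+R_\nu\Lip\kappa$ and $|\Omega|/R_\nu^2$ are bounded. Therefore
\[
M(r_\nu/K)-M(r_\nu)=\int\kappa\,d(Z-\dv W)\leq o(T(r_\nu)).
\]
This holds for every fixed $K$. So it also holds with $K$ replaced by a sequence
$K_\nu$ that tends to infinity slowly enough, and we may arrange that
$\rho_\nu=r_\nu/K_\nu\to\infty$. By Lemma \ref{Lslow},
\[
M(r_\nu)\geq M(\rho_\nu)-o(T(r_\nu))\geq-o(T(r_\nu)).
\]
This proves (\ref{goal}) in Case 2.

Now let $E$ be the set of $r\geq1$ with $M(r)<-3nk\epsilon T(r)$. By
(\ref{goal}), the points of $E$ that satisfy (\ref{good}) form a bounded set. By
Lemma \ref{Lgrowth}, the upper logarithmic density of $E$ is at most $c(m+1)$.
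Neither $E$ nor $m$ depends on $c$, so this density is zero. Since
\[
N(r,Z)=N_g(r,H_0)+n(k-1)N^{[1]}_g(r,H_0)
\]
and $\epsilon$ is arbitrary, Theorem \ref{ThA} follows.\hfill$\square$

\medskip

We turn to Theorem \ref{ThB}. By Jensen's formula, the mean of $\ell_{H_j}$ on
$|z|=r$ is $T(r)-N_g(r,H_j)+O(1)$. So Lemmas \ref{LNochka} and \ref{LCartan}
give
\[
\Big\Vert\ \Theta(q-2N+n)T(r)+N_W(r)
\leq\sum_{j=0}^q\omega_jN_g(r,H_j)+\frac{\Theta\epsilon}2\,T(r).
\]
Insert the lower bound for $N_W(r)$ from Theorem \ref{ThA}, with
$\Theta\epsilon/2$ in place of $\epsilon$. Since $\omega_0\leq1$, the term
$N_g(r,H_0)$ in that bound absorbs the term $j=0$ on the right. Using
$\omega_j\leq\Theta$ for the other terms, we obtain
\[
\Big\Vert\ \Theta(q-2N+n-\epsilon)T(r)+n(k-1)N_g^{[1]}(r,H_0)
\leq\Theta\sum_{j=1}^qN_g(r,H_j).
\]
Dividing by $\Theta\leq1$ gives (\ref{B}). To get the defect relation, divide
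(\ref{B}) by $T(r)$, let $r\to\infty$ outside the exceptional set, and then let
$\epsilon\to0$.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{C} H. Cartan, {\it Sur les z\'eros des combinaisons lin\'eaires de $p$
fonctions holomorphes donn\'ees}, Mathematica (Cluj) {\bf 7} (1933), 5--31.

\bibitem{DTT} G. Dethloff, T. V. Tan and D. D. Thai, {\it An extension of the
Cartan--Nochka second main theorem for hypersurfaces}, arXiv:0911.2562.

\bibitem{E} A. Eremenko, {\it On the second main theorem of Cartan},
arXiv:1409.4850.

\bibitem{ES} A. Eremenko and M. Sodin, {\it The value distribution of
meromorphic functions and meromorphic curves from the point of view of potential
theory}, St. Petersburg Math. J. {\bf 3} (1992), 109--136.

\bibitem{FW} G. Frank and G. Weissenborn, {\it Rational deficient functions of
meromorphic functions}, Bull. London Math. Soc. {\bf 18} (1986), 29--33.

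\bibitem{GHX} B. Guo, L. Hou and S.-Y. Xie, {\it A sharp second main theorem for
entire curves on surfaces}, arXiv:2612.40979.

\bibitem{Ha} W. K. Hayman, {\it Meromorphic Functions}, Clarendon Press, Oxford,
1964.

\bibitem{HL} G. Heier and A. Levin, {\it A Schmidt--Nochka theorem for closed
subschemes in subgeneral position}, arXiv:2308.11460.

\bibitem{Ho} L. H\"ormander, {\it Notions of Convexity}, Birkh\"auser, Boston,
1994.

\bibitem{M} E. Mues, {\it \"Uber eine Defekt- und Verzweigungsrelation f\"ur die
Ableitung meromorpher Funktionen}, Manuscripta Math. {\bf 5} (1971), 275--297.

\bibitem{N} E. I. Nochka, {\it On the theory of meromorphic functions}, Soviet
Math. Dokl. {\bf 27} (1983), 377--381.

\bibitem{NC} {\it The Nochka--Cartan theorem for divisors on projective
varieties}, preprint, arXiv:2612.27923.

\bibitem{R1} M. Ru, {\it On a general form of the second main theorem}, Trans.
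Amer. Math. Soc. {\bf 349} (1997), 5093--5105.

\bibitem{R2} M. Ru, {\it Holomorphic curves into algebraic varieties}, Ann. of
Math. {\bf 169} (2009), 255--267.

\bibitem{Y} K. Yamanoi, {\it Zeros of higher derivatives of meromorphic
functions in the complex plane}, Proc. London Math. Soc. {\bf 106} (2013),
703--780.

\end{thebibliography}
\end{document}
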